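\documentclass{amsart}
\usepackage{amssymb}
\usepackage[colorlinks,citecolor=blue,urlcolor=black,linkcolor=black]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{THMA}{Theorem A}
\newtheorem*{THMB}{Theorem B}
\newtheorem*{THMC}{Theorem C}
\newtheorem*{THMD}{Theorem D}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}{Claim}[thm]
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{results}[thm]{Results}
\newtheorem{remark}[thm]{Remark}
\newtheorem{Q}[thm]{Question}

\renewcommand{\restriction}{\mathbin\upharpoonright}
\newcommand\sqx{\mathrel{_{\chi}{\sqsubseteq}}}
\newcommand\sq{\sqsubseteq}
\newcommand\s{\subseteq}
\newcommand\br{\blacktriangleright}
\newcommand\zfc{\textsf{\textup{ZFC}}}
\newcommand\gch{\textup{GCH}}
\newcommand\ma{\textup{MA}_{\aleph_1}}
\DeclareMathOperator{\cf}{cf}
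\DeclareMathOperator{\coll}{Coll}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\rng}{Im}
\DeclareMathOperator{\otp}{otp}
\DeclareMathOperator{\acc}{acc}
\DeclareMathOperator{\nacc}{nacc}
\DeclareMathOperator{\chr}{Chr}
\DeclareMathOperator{\tr}{tr}

\title{Square, weak compactness and the chromatic number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that, for every regular uncountable cardinal $\kappa$, the principle $\square(\kappa)$ alone yields a graph of size and chromatic number $\kappa$ all of whose smaller subgraphs are countably chromatic. In the other direction, there is no such graph of size $\aleph_2$ once a weakly compact cardinal has been L\'evy-collapsed to $\aleph_2$. Thus the Foreman--Laver reflection property, originally obtained from a huge cardinal, is equiconsistent with a weakly compact cardinal.

We also prove that Martin's Maximum is consistent with the existence of such graphs at all regular uncountable cardinals.
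\end{abstract}
\maketitle

\section{Introduction}

\begin{defn}
Let $\mathcal G$ be a graph, with vertex set $V(\mathcal G)$.
\begin{enumerate}
\item A function on $V(\mathcal G)$ is a \emph{chromatic coloring} if adjacent vertices receive distinct values. The least number of values of such a function is the \emph{chromatic number} $\chr(\mathcal G)$.
\item $\mathcal G$ is \emph{$(\mu,\theta)$-chromatic} if $\chr(\mathcal G)=\theta$, while all subgraphs with fewer than $|V(\mathcal G)|$ vertices have chromatic number at most $\mu$.
\end{enumerate}
Following \cite{LHR}, we write $\mathcal E(\mu,\kappa)$ if some graph of size $\kappa$ is $(\mu,\kappa)$-chromatic.
\end{defn}

The statement $\mathcal E(\aleph_0,\kappa)$ is the most extreme failure at $\kappa$ of the compactness theorem of de Bruijn and Erd\H{o}s \cite{dBE}. It is trivially true for $\kappa=\aleph_1$, and it is false if $\kappa$ is singular or weakly compact. This paper is about what is needed to make it true, and what is needed to make it false.

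Lambie-Hanson and Rinot \cite{LHR} obtained incompactness from square principles that are compatible with a good deal of reflection. By their Theorems B and C, if $\lambda$ is uncountable and $\gch+\square(\lambda^+)$ holds, then there is an $(\aleph_0,\ge\lambda)$-chromatic graph of size $\lambda^+$. They reach $\mathcal E(\aleph_0,\lambda^+)$ if, in addition, either $\lambda$ is singular or there is a stationary subset of $\lambda^+$ all of whose stationary subsets reflect. They have parallel results, with $\chi$ in place of $\aleph_0$, for a principle $\square(\lambda^+,{\sq_\chi})$. We shall work with the following consequence of that principle (see Remark~\ref{weaker}).

\begin{defn}\label{square}
For infinite regular cardinals $\chi<\kappa$, the principle $\square(\kappa,{\sqx})$ says that there is a $C$-sequence $\langle C_\alpha\mid\alpha<\kappa\rangle$ such that:
\begin{itemize}
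\item $C_\delta=C_\alpha\cap\delta$ whenever $\alpha<\kappa$ and $\delta\in\acc(C_\alpha)\cap E^\kappa_{\ge\chi}$;
\item for each club $D\s\kappa$, there is $\delta\in\acc(D)\cap E^\kappa_{\ge\chi}$ with $C_\delta\neq D\cap\delta$.
\end{itemize}
\end{defn}

The case $\chi=\aleph_0$ is $\square(\kappa)$. Our first theorem removes $\gch$, the reflection hypothesis and the restriction to successor cardinals, and it always attains the largest possible chromatic number.

\begin{THMA}
For every regular uncountable cardinal $\kappa$, $\square(\kappa)$ implies $\mathcal E(\aleph_0,\kappa)$.

More generally, suppose that $\chi<\kappa$ are infinite regular cardinals and $\square(\kappa,{\sqx})$ holds. Then there is a $(\chi,\kappa)$-chromatic graph $\mathcal G$ of size $\kappa$ such that, for every graph $\mathcal H$,
$$\chr(\mathcal G\times\mathcal H)=\min\{\kappa,\chr(\mathcal H)\}.$$
\end{THMA}

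This appears to be new even for $\kappa=\aleph_2$ in the presence of $\gch+\square_{\aleph_1}$. The clause on products gives all intermediate chromatic numbers, with any prescribed finite lower bound on the odd girth (Corollary~\ref{girth}).

We turn to compactness. Foreman and Laver \cite{FL} used a huge cardinal to obtain a model of $\gch$ in which $\mathcal E(\aleph_0,\aleph_2)$ fails. The later proofs known to us \cite{For98,EsHa} start from huge cardinals as well, and we know of no earlier proof that any large cardinal is needed. We determine the exact consistency strength.

\begin{THMB}
The following are equiconsistent over $\zfc$:
\begin{enumerate}
\item there is a weakly compact cardinal;
\item $\mathcal E(\aleph_0,\kappa)$ fails for some regular uncountable cardinal $\kappa$;
\item $\gch$ holds, and every graph of size and chromatic number $\aleph_2$ has a subgraph of size and chromatic number $\aleph_1$.
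\end{enumerate}
\end{THMB}

The lower bound comes from Theorem~A. The model for the upper bound is simply the L\'evy collapse, and the work lies in the following theorem of $\zfc$.

\begin{THMC}
Suppose that $\mu,\lambda$ are infinite cardinals, $\mu$ is regular, and $\lambda^\mu=\lambda$. If a graph of size $\lambda^+$ has chromatic number at most $\mu$ in some $\mu^+$-closed forcing extension, then its chromatic number in the ground model is at most $\lambda$.
\end{THMC}

Finally, Theorem~A of \cite{LHR} shows that Martin's Maximum and Rado's Conjecture are each consistent with $\mathcal E(\aleph_2,\kappa)$ holding for all regular $\kappa>\aleph_2$. We lower the first parameter in both results.

\begin{THMD}
If $\zfc$ is consistent with a supercompact cardinal, then so is each of the following:
\begin{enumerate}
\item Martin's Maximum, and $\mathcal E(\aleph_0,\kappa)$ for all regular uncountable $\kappa$;
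\item Rado's Conjecture, and $\mathcal E(\aleph_1,\kappa)$ for all regular $\kappa>\aleph_1$.
\end{enumerate}
\end{THMD}

Clause~(1) is best possible. Martin's Maximum implies Fodor-type reflection \cite{FJSSU}, and hence that every graph of uncountable coloring number has a subgraph of size $\aleph_1$ of uncountable coloring number \cite{FSSU}. So reflection of this kind for the coloring number is compatible with maximal incompactness for the chromatic number at all regular uncountable cardinals at once. We do not know whether Clause~(2) is best possible (Question~\ref{qrado}).

\subsection*{Organization of this paper}
In Section~\ref{incompactness}, we define a graph from walks on ordinals and prove Theorem~A. In Section~\ref{compactness}, we study on-line colorings of uncountable length and prove Theorem~C. These two sections are independent of each other. Section~\ref{consistency} contains the proofs of Theorems B and~D.

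\subsection*{Notation}
For a set of ordinals $C$, let $\acc(C):=\{\alpha\in C\mid \sup(C\cap\alpha)=\alpha>0\}$ and $\nacc(C):=C\setminus\acc(C)$. We write $D\sq C$ if $D$ is an initial segment of $C$. The set of ordinals below $\kappa$ of cofinality $\chi$ is $E^\kappa_\chi$, and $E^\kappa_{\ge\chi}$ is defined analogously. A \emph{$C$-sequence} over $\kappa$ is a sequence $\langle C_\alpha\mid\alpha<\kappa\rangle$ in which $C_\alpha$ is a club in $\alpha$ for each limit $\alpha$; we always take $C_0=\emptyset$ and $C_{\alpha+1}=\{\alpha\}$.

The subgraph of $\mathcal G$ induced on $X\cap V(\mathcal G)$ is $\mathcal G\restriction X$. The product $\mathcal G\times\mathcal H$ has vertex set $V(\mathcal G)\times V(\mathcal H)$, and two of its vertices are adjacent iff they are adjacent in both coordinates. A forcing is \emph{$\mu^+$-closed} if all decreasing sequences of length less than $\mu^+$ have lower bounds. Concatenation of sequences is denoted by juxtaposition. Numbered references to \cite{LHR} follow its arXiv version.

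\section{Incompactness from square}\label{incompactness}

The following are the closest predecessors of Theorem~A, besides the results of \cite{LHR} quoted above.

\begin{results}[Incompactness]\hfill
\begin{itemize}
\item (Erd\H{o}s--Hajnal, \cite{EH68}) Under CH, some graph of size $\aleph_2$ is $(\aleph_0,\aleph_1)$-chromatic.
\item (Baumgartner, \cite{Bau}) $\gch+\mathcal E(\aleph_0,\aleph_2)$ can be forced.
\item (Shelah, \cite{Sh}) In $L$, $\mathcal E(\aleph_0,\kappa)$ holds at each regular uncountable $\kappa$ that is not weakly compact.
\item (Rinot, \cite{Rin15}) $\square_\lambda$ and $2^\lambda=\lambda^+$ together give $(\aleph_0,\theta)$-chromatic graphs of size $\lambda^+$ for all infinite $\theta\le\lambda$, and also for $\theta=\lambda^+$ when $\lambda$ is singular.
\end{itemize}
\end{results}

\begin{remark}\label{weaker}
The principle $\square(\kappa,{\sq_\chi})$ of \cite{LHR} asks that $C_\delta=C_\alpha\cap\delta$ for all $\delta\in\acc(C_\alpha)$ whenever $\otp(C_\alpha)\ge\chi$, and that no club $D\s\kappa$ satisfy $C_\delta=D\cap\delta$ for all $\delta\in\acc(D)$. Such a sequence witnesses $\square(\kappa,{\sqx})$. Indeed, the first bullet of Definition~\ref{square} is clear, and if $C_\delta=D\cap\delta$ for all $\delta\in\acc(D)\cap E^\kappa_{\ge\chi}$, then coherence propagates this equality to all $\delta\in\acc(D)$.
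\end{remark}

In \cite{Rin15,LHR}, the chromatic number is made large by having the $C$-sequence guess the color classes, which is where cardinal arithmetic enters. Our graph involves no guessing. Its vertices are intervals of ordinals, and its edges are read off Todorcevic's walks \cite{Tod87,Tod07}.

Until the proof of Theorem~A, we fix infinite regular cardinals $\chi,\kappa$ with $\chi^+<\kappa$, and a witness $\langle C_\alpha\mid\alpha<\kappa\rangle$ to $\square(\kappa,{\sqx})$.

\subsection{Weighted walks}

We first assign weights to ordinals. The lemma is a variant of known splitting arguments for square sequences; see \cite{Rin14,BR}.

\begin{lemma}\label{weights}
There are a function $h:\kappa\rightarrow\chi$ and stationary sets $S_i\s E^\kappa_{\ge\chi}$, for $i<\chi$, such that $h(\zeta)=i$ whenever $\delta\in S_i$, $\delta\le\zeta<\kappa$ and $C_\zeta\cap\delta=C_\delta$.
\end{lemma}
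\begin{proof}
For $\eta,\tau<\kappa$, let $S_{\eta,\tau}:=\{\delta\in E^\kappa_{\ge\chi}\mid \delta>\eta\ \&\ \min(C_\delta\setminus\eta)=\tau\}$. We claim that, for some $\eta$, the set $S_{\eta,\tau}$ is stationary for cofinally many $\tau$.

Suppose not. By Fodor's lemma, for each $\eta$ there are $g(\eta)<\kappa$ and a club $D_\eta$ such that $\min(C_\delta\setminus\eta)<g(\eta)$ for all $\delta\in D_\eta\cap E^\kappa_{\ge\chi}$ above $\eta$. Let $T$ be the stationary set of all $\delta\in E^\kappa_{\ge\chi}$ that are closed under $g$ and lie in $\bigcap_{\eta<\delta}D_\eta$. If $\delta<\delta'$ are in $T$, then $\min(C_{\delta'}\setminus\eta)<\delta$ for all $\eta<\delta$, so $\delta\in\acc(C_{\delta'})$ and $C_\delta=C_{\delta'}\cap\delta$. Hence $D:=\bigcup_{\delta\in T}C_\delta$ is a club with $D\cap\delta=C_\delta$ for all $\delta\in T$. By coherence, the same equality holds for all $\delta\in\acc(D)\cap E^\kappa_{\ge\chi}$. This is a contradiction.

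Fix $\eta$ as claimed, and distinct ordinals $\tau_i$, for $i<\chi$, such that $S_i:=S_{\eta,\tau_i}$ is stationary. Let $h(\zeta):=i$ if $\tau_i$ is the least element of $C_\zeta\setminus\eta$, and let $h(\zeta):=0$ if there is no such $i$.
\end{proof}

For $\xi\le\beta<\kappa$, the \emph{walk} from $\beta$ to $\xi$ is the sequence $\beta=\beta_0>\dots>\beta_l=\xi$ given by $\beta_{n+1}:=\min(C_{\beta_n}\setminus\xi)$. Put $\tr(\xi,\beta):=\{\beta_n\mid n<l\}$ and, for $i<\chi$,
$$w_i(\xi,\beta):=|\{\zeta\in\tr(\xi,\beta)\mid h(\zeta)=i\}|.$$
Thus $w_i(\beta,\beta)=0$, and for fixed $\xi\le\beta$, only finitely many of the numbers $w_i(\xi,\beta)$ are nonzero. For $\alpha,\beta<\kappa$, define $d^i_{\alpha\beta}:\min\{\alpha,\beta\}+1\rightarrow\mathbb Z$ by
$$d^i_{\alpha\beta}(\xi):=w_i(\xi,\alpha)-w_i(\xi,\beta).$$

\begin{lemma}\label{germ}
Suppose that $\delta\in E^\kappa_{\ge\chi}$ and $\delta\le\beta<\kappa$. Then there is $\epsilon<\delta$ such that, for every $i<\chi$:
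\begin{enumerate}
\item $d^i_{\beta\delta}$ is constant on $[\epsilon,\delta)$;
\item if $\delta\in S_i$, then $w_i(\xi,\beta)>0$ for all $\xi\in[\epsilon,\delta)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\beta_0>\dots>\beta_l$ be the walk from $\beta$ to $\delta$, and let $m\le l$ be least with $\sup(C_{\beta_m}\cap\delta)=\delta$. Either $\beta_m=\delta$ or $\delta\in\acc(C_{\beta_m})$, and in both cases $C_{\beta_m}\cap\delta=C_\delta$. Choose $\epsilon<\delta$ above $\sup(C_{\beta_n}\cap\delta)$ for all $n<m$. For $\xi\in[\epsilon,\delta)$, the walk from $\beta$ to $\xi$ begins with $\beta_0,\dots,\beta_m$ and then steps to $\min(C_\delta\setminus\xi)$. So
$$\tr(\xi,\beta)=\{\beta_0,\dots,\beta_m\}\cup(\tr(\xi,\delta)\setminus\{\delta\}).$$
This gives (1). If $\delta\in S_i$, then $h(\beta_m)=i$, which gives (2).
\end{proof}

Say that a function $f$ on an ordinal \emph{jumps} at a nonzero $\zeta\in\dom(f)$ if there is no $\eta<\zeta$ such that $f$ is constant on $[\eta,\zeta]$. If $\alpha<\beta$ and $f(\alpha)\neq f(\beta)$, then $f$ jumps somewhere in $(\alpha,\beta]$, namely at the least $\zeta>\alpha$ with $f(\zeta)\ne f(\alpha)$.

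\begin{defn}
For $\alpha,\beta<\kappa$, let
$$J(\alpha,\beta):=\{(\zeta,j)\in\kappa\times\chi\mid d^i_{\alpha\beta}\text{ jumps at }\zeta\text{ for some }i\in[j,\chi)\}.$$
For an interval $I\s\kappa$, let $o(\alpha,\beta;I)$ be the order type of $J(\alpha,\beta)\cap(I\times\chi)$ under the lexicographic ordering.
\end{defn}

\begin{lemma}\label{fewjumps}
For all $\alpha,\beta<\kappa$, we have $|J(\alpha,\beta)|<\chi$. In particular, $o(\alpha,\beta;I)<\chi$ for every $I$.
\end{lemma}
\begin{proof}
For $\delta\le\min\{\alpha,\beta\}$, let $A_\delta$ be the set of $\zeta\le\delta$ at which some $d^i_{\alpha\beta}$ jumps, and let $Z_\delta$ be the set of $i<\chi$ such that $d^i_{\alpha\beta}$ is not identically zero on $[0,\delta]$. We show by induction on $\delta$ that both sets have size less than $\chi$. The point $\delta$ itself contributes at most one element to $A_\delta$ and finitely many to $Z_\delta$.

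$\br$ If $\cf(\delta)<\chi$, which includes the zero and successor cases, use the regularity of $\chi$.

$\br$ If $\cf(\delta)\ge\chi$, apply Lemma~\ref{germ} to $\alpha$ and to $\beta$ to find $\epsilon<\delta$ such that every $d^i_{\alpha\beta}=d^i_{\alpha\delta}-d^i_{\beta\delta}$ is constant on $[\epsilon,\delta)$. Then $A_\delta\setminus A_\epsilon$ and $Z_\delta\setminus Z_\epsilon$ are finite.

For $\delta=\min\{\alpha,\beta\}$, we have $J(\alpha,\beta)\s A_\delta\times(\sup(Z_\delta)+1)$.
\end{proof}

We shall also use that any two subsets $A,B$ of a well-ordered set satisfy
\begin{equation}\label{union}
\otp(A\cup B)\le\otp(A)+\otp(B)\cdot2.
\end{equation}
To see this, put $a:=\otp(A)$ and $b:=\otp(B)$, and recall that $\otp(A\cup B)$ is at most the natural sum $a\oplus b$. We may assume that $b>0$. If $\omega^\xi\cdot n$ is the leading term of the Cantor normal form of $b$, then $a\oplus b<a+\omega^\xi\cdot(n+1)\le a+b\cdot 2$.

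\subsection{The graph}

\begin{defn}\label{graph}
The vertices of $\mathcal G$ are the pairs $(\epsilon,\alpha)$ with $\epsilon<\alpha<\kappa$. We join $(\epsilon,\alpha)$ and $(\epsilon',\beta)$ by an edge if $\epsilon'<\epsilon<\alpha<\beta$ and
\begin{equation}\label{edge}
w_i(\alpha,\beta)>0\quad\text{for some }i<\chi\text{ with }i\ge o(\alpha,\beta;(\epsilon,\alpha])\cdot 2.
\end{equation}
\end{defn}

In words, the walk from $\beta$ to $\alpha$ visits an ordinal whose weight is large compared to the amount of disagreement between $\alpha$ and $\beta$ on $(\epsilon,\alpha]$.

\begin{lemma}\label{upper}
Every subgraph of $\mathcal G$ of size less than $\kappa$ has chromatic number at most $\chi$.
\end{lemma}
\begin{proof}
As $\kappa$ is regular, it suffices to fix $\gamma<\kappa$ and color the vertices $(\epsilon,\alpha)$ with $\alpha<\gamma$. Let
$$c(\epsilon,\alpha):=\bigl(\langle w_i(\alpha,\gamma)\mid i<\chi\rangle,\ o(\alpha,\gamma;(\epsilon,\alpha])\bigr).$$
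The first coordinate has finite support and the second is below $\chi$, so $c$ takes at most $\chi$ many values.

Suppose that $\epsilon'<\epsilon<\alpha<\beta<\gamma$, that $i$ witnesses \eqref{edge}, and that the first coordinates of $c(\epsilon,\alpha)$ and $c(\epsilon',\beta)$ agree. We show that the second coordinates differ. Put $a:=o(\beta,\gamma;(\epsilon,\alpha])$ and $b:=o(\alpha,\beta;(\epsilon,\alpha])$.

On $[0,\alpha]$, we have $d^j_{\alpha\gamma}=d^j_{\alpha\beta}+d^j_{\beta\gamma}$ for all $j<\chi$, and a sum can jump only where a summand does. So $J(\alpha,\gamma)\s J(\beta,\gamma)\cup J(\alpha,\beta)$, and \eqref{union} yields
$$o(\alpha,\gamma;(\epsilon,\alpha])\le a+b\cdot2\le a+i.$$

On the other hand, since $w_i(\alpha,\gamma)=w_i(\beta,\gamma)$ and $w_i(\alpha,\beta)>0$,
$$d^i_{\beta\gamma}(\alpha)=w_i(\alpha,\beta)-w_i(\alpha,\gamma)>-w_i(\beta,\gamma)=d^i_{\beta\gamma}(\beta).$$
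So $d^i_{\beta\gamma}$ jumps at some $\zeta\in(\alpha,\beta]$, and $\{\zeta\}\times(i+1)\s J(\beta,\gamma)$. Therefore
\[o(\beta,\gamma;(\epsilon',\beta])\ge a+i+1.\qedhere\]
\end{proof}

The next lemma supplies the edges. It is essential that $\epsilon^*$ depends on $B$ alone.

\begin{lemma}\label{key}
For every cofinal $B\s\kappa$, there is $\epsilon^*<\kappa$ such that, whenever $\epsilon^*\le\epsilon<\alpha<\kappa$, some $\beta\in B$ above $\alpha$ satisfies \eqref{edge}.
\end{lemma}
\begin{proof}
Let $i<\chi$. For each $\delta\in S_i$, apply Lemma~\ref{germ}(2) to $\delta$ and $\min(B\setminus\delta)$. By Fodor's lemma, a single $\epsilon_i$ works for cofinally many $\delta\in S_i$. It follows that for every $\delta<\kappa$ we may choose $\beta_{\delta,i}\in B\setminus\delta$ such that
$$w_i(\xi,\beta_{\delta,i})>0\quad\text{for all }\xi\in[\epsilon_i,\delta).$$

Now let $\delta\in E^\kappa_{\chi^+}$ be above $\sup_{i<\chi}\epsilon_i$. By Lemma~\ref{germ}(1), and since $\cf(\delta)>\chi$, there is an ordinal $\eta_\delta$ with $\sup_{i<\chi}\epsilon_i\le\eta_\delta<\delta$ such that, for all $i,j<\chi$, the function $w_j(\cdot,\beta_{\delta,i})-w_j(\cdot,\delta)$ is constant on $[\eta_\delta,\delta)$. By Fodor's lemma, fix $\epsilon^*$ such that $\eta_\delta=\epsilon^*$ for cofinally many $\delta$.

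Given $\epsilon^*\le\epsilon<\alpha<\kappa$, pick $\delta>\alpha$ with $\eta_\delta=\epsilon^*$. Put $i:=o(\alpha,\delta;(\epsilon,\alpha])\cdot2$, which is below $\chi$ by Lemma~\ref{fewjumps}, and put $\beta:=\beta_{\delta,i}$. For each $j<\chi$, the functions $d^j_{\alpha\beta}$ and $d^j_{\alpha\delta}$ differ by a constant on $[\epsilon,\alpha]$, so they have the same jumps in $(\epsilon,\alpha]$. Hence $o(\alpha,\beta;(\epsilon,\alpha])\cdot2=i$. Finally, $w_i(\alpha,\beta)>0$, because $\alpha\in[\epsilon_i,\delta)$.
\end{proof}

\begin{proof}[Proof of Theorem~A]
We shall find a graph $\mathcal G$ of size $\kappa$ whose smaller subgraphs have chromatic number at most $\chi$, together with a notion of a \emph{large} set of vertices, such that:
\begin{enumerate}
\item[(i)] every partition of $V(\mathcal G)$ into fewer than $\kappa$ pieces has a large piece;
\item[(ii)] any two large sets, distinct or not, are joined by an edge.
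\end{enumerate}

$\br$ If $\kappa=\chi^+$, take the complete graph on $\kappa$, and call a set large if it has size $\kappa$.

$\br$ If $\kappa>\chi^+$, take the graph of Definition~\ref{graph}, to which Lemma~\ref{upper} applies. Call $P$ large if $P_\epsilon:=\{\alpha\mid(\epsilon,\alpha)\in P\}$ is cofinal in $\kappa$ for cofinally many $\epsilon<\kappa$. Clause~(i) follows from the regularity of $\kappa$. For Clause~(ii), let $P,P'$ be large. Fix $\epsilon'$ such that $B:=P'_{\epsilon'}$ is cofinal, and let $\epsilon^*$ be given by Lemma~\ref{key}. Pick $(\epsilon,\alpha)\in P$ with $\epsilon>\max\{\epsilon',\epsilon^*\}$. Then $(\epsilon,\alpha)$ is adjacent to $(\epsilon',\beta)$ for some $\beta\in B$.

\smallskip

By (i) and (ii), $\chr(\mathcal G)=\kappa$. Let $\mathcal H$ be any graph. The two projections show that $\chr(\mathcal G\times\mathcal H)\le\min\{\kappa,\chr(\mathcal H)\}$. Conversely, let $c$ be a chromatic coloring of $\mathcal G\times\mathcal H$ with $\theta<\kappa$ colors. For each $x\in V(\mathcal H)$, use (i) to choose a color $c'(x)$ such that $\{v\in V(\mathcal G)\mid c(v,x)=c'(x)\}$ is large. By (ii), $c'$ is a chromatic coloring of $\mathcal H$. So $\chr(\mathcal H)\le\theta$.
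\end{proof}

\begin{cor}\label{girth}
Suppose that $\chi<\kappa$ are infinite regular cardinals and $\square(\kappa,{\sqx})$ holds. For every cardinal $\theta\in[\chi,\kappa]$ and every $n<\omega$, there is a $(\chi,\theta)$-chromatic graph of size $\kappa$ with no odd cycle of length at most $n$.
\end{cor}
\begin{proof}
By \cite{EH66}, there is a graph $\mathcal H$ of size and chromatic number $\theta$ with no odd cycle of length at most $n$. Take $\mathcal G\times\mathcal H$, with $\mathcal G$ as in Theorem~A. Its smaller subgraphs are colored through the projection to $\mathcal G$, and the projection to $\mathcal H$ rules out short odd cycles.
\end{proof}

\begin{remark}
Theorem~A is sharp in two respects. First, $\chi$ cannot in general be lowered in the conclusion. By \cite[Corollary~4.7]{LHR}, the hypothesis may hold with $\chi$ supercompact, and then $\mathcal E(\theta,\kappa)$ fails for all $\theta<\chi$. Second, one cannot allow countably many clubs at each level. In the model of \cite{JOR}, $\square_{\aleph_\omega,\omega}$ holds and $\mathcal E(\aleph_1,\aleph_{\omega+1})$ fails.
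\end{remark}

\begin{Q}
Does $\square(\kappa,{<}\omega)$, which allows finitely many clubs at each level, imply $\mathcal E(\aleph_0,\kappa)$?
\end{Q}

\section{Compactness from closed forcing}\label{compactness}

\begin{results}[Compactness]\hfill
\begin{itemize}
\item (Foreman--Laver, \cite{FL}) From a huge cardinal, one can force $\gch$ together with the failure of $\mathcal E(\aleph_0,\aleph_2)$.
\item (Foreman, \cite{For98}) Relative to a huge cardinal, $\aleph_2$ can carry a uniform, countably complete, $\aleph_1$-dense ideal. Such an ideal refutes $\mathcal E(\aleph_0,\aleph_2)$.
\item (Eskew--Hayut, \cite{EsHa}) Relative to a huge cardinal, the Foreman--Laver property can hold simultaneously at all possible pairs of cardinals below $\aleph_\omega$.
\item (Jirattikansakul--Oren--Rinot, \cite{JOR}, extending Shelah, \cite{Sh}) Relative to a supercompact cardinal, instances of compactness can hold at the successors of all singular cardinals.
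\end{itemize}
\end{results}

Theorem~C plays a role similar to that of the Foreman--Woodin transfer of ideals in \cite{For98,EsHa}: it trades a closed forcing that collapses $\lambda^+$ for a coloring with $\lambda$ colors. Our proof uses no ideals and no guessing principles. It combines a game with ordinal bounds, in the spirit of Rubin and Shelah \cite{RS}, with a morass-like configuration of two isomorphic models.

Throughout this section, $\mu$ and $\lambda$ are as in Theorem~C, $\kappa:=\lambda^+$, and $\mathcal G$ is a graph on $\kappa$ that has chromatic number at most $\mu$ in some $\mu^+$-closed forcing extension.

\subsection{On-line colorings}

For $a\le\kappa$, let $Q(a)$ be the set of all sequences of length less than $\mu^+$ with values in $a$.

\begin{lemma}\label{online}
There is a sequence $\vec c=\langle c_s\mid s\in Q(\kappa)\rangle$ such that each $c_s:\rng(s)\rightarrow\mu$ is a chromatic coloring of $\mathcal G\restriction\rng(s)$, and $c_s\s c_t$ whenever $s\s t$.
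\end{lemma}
\begin{proof}
Let $p_\emptyset$ be a condition of a $\mu^+$-closed forcing which forces that $\dot c$ is a chromatic coloring of $\mathcal G$ into $\mu$. By recursion on the length of $s$, choose a condition $p_s$ that extends $p_r$ for all $r\subsetneq s$ and decides $\dot c(v)$ for all $v\in\rng(s)$. Let $c_s(v)$ be the decided value.
\end{proof}

Fix such a sequence $\vec c$. When we write $c_s(v)=k$, we mean in particular that $v\in\rng(s)$. We show that the color of a vertex can be controlled against an opponent who intervenes finitely many times, provided that the opponent announces bounds for these interventions in advance.

\begin{defn}\label{plan}
Suppose that $n\ge1$, that $\gamma_1<\dots<\gamma_n\le\kappa$ are limit ordinals, that $v<\gamma_n$, and that $s\in Q(\kappa)$. A \emph{plan} for $(s,v,\gamma_1,\dots,\gamma_n)$ consists of a color $k<\mu$, ordinals $a_i<\gamma_i$ for $1\le i\le n$, and a sequence $u\in Q(a_1)$, such that the following holds for every choice of ordinals $b_i<\gamma_i$, $1\le i\le n$:
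\begin{multline}\label{game}
\forall t_1\in Q(b_1)\ \exists u_2\in Q(a_2)\ \forall t_2\in Q(b_2)\ \cdots\ \exists u_n\in Q(a_n)\ \forall t_n\in Q(b_n)\\
\bigl[c_{s\,u\,t_1u_2t_2\cdots u_nt_n}(v)=k\bigr].
\end{multline}
\end{defn}

Note that a plan remains a plan if $a_i$ is increased within $\gamma_i$.

\begin{lemma}\label{plans}
If every $\gamma_i$ has cofinality at least $\mu$, then there is a plan for $(s,v,\gamma_1,\dots,\gamma_n)$.
\end{lemma}
\begin{proof}
We argue by induction on $n$, for all $s$, $v$ and $\gamma_1,\dots,\gamma_n$ simultaneously. For $n=1$, take $u:=\langle v\rangle$, $a_1:=v+1$ and $k:=c_{su}(v)$.

Let $n>1$. For $r\in Q(\kappa)$, $k<\mu$, and tuples $\vec a,\vec b$ whose indices include $2,\dots,n$, let $\Phi(r,k,\vec a,\vec b)$ be the statement
$$\exists u_2\in Q(a_2)\ \forall t_2\in Q(b_2)\cdots\exists u_n\in Q(a_n)\ \forall t_n\in Q(b_n)\ [c_{r\,u_2t_2\cdots u_nt_n}(v)=k].$$
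This statement is preserved when the $a_i$ are increased. Also, if $r'\in Q(a_2)$, then $\Phi(rr',k,\vec a,\vec b)$ implies $\Phi(r,k,\vec a,\vec b)$, since $r'$ can be absorbed into $u_2$.

Suppose that there is no plan. Let $\langle k_\iota\mid\iota<\mu\rangle$ list each element of $\mu$ cofinally often. By recursion on $\iota<\mu$, we choose $\vec a^\iota,\vec b^\iota\in\prod_{i=1}^n\gamma_i$ and $t^\iota\in Q(b^\iota_1)$. For $\iota\le\mu$, let $r^\iota$ denote the concatenation of $\langle t^{\iota'}\mid\iota'<\iota\rangle$.

At stage $\iota$, use $\cf(\gamma_i)\ge\mu$ to choose $a^\iota_i<\gamma_i$ above $a_i^{\iota'}$ and $b_i^{\iota'}$ for all $\iota'<\iota$. Make sure also that $a^\iota_i>\gamma_{i-1}$ for $i\ge2$, and that $a^\iota_n>v$. Then $r^\iota\in Q(a^\iota_1)$. Since $(k_\iota,\vec a^\iota,r^\iota)$ is not a plan, we can choose $\vec b^\iota$ and $t^\iota\in Q(b^\iota_1)$ such that
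\begin{equation}\label{fail}
\neg\Phi(s\,r^{\iota+1},k_\iota,\vec a^\iota,\vec b^\iota).
\end{equation}

At the end, $r^\mu\in Q(\gamma_1)$. For $2\le i\le n$, put $\delta_i:=\sup_{\iota<\mu}a^\iota_i$. These ordinals have cofinality $\mu$, and they satisfy $\gamma_{i-1}<\delta_i\le\gamma_i$ and $v<\delta_n$. By the induction hypothesis, there is a plan for $(s\,r^\mu,v,\delta_2,\dots,\delta_n)$. In particular, there are $k<\mu$ and $a_i<\delta_i$, $2\le i\le n$, such that $\Phi(s\,r^\mu,k,\vec a,\vec b)$ holds whenever $b_i<\delta_i$ for $2\le i\le n$.

Choose $\iota<\mu$ with $k_\iota=k$ and $a_i^\iota\ge a_i$ for $2\le i\le n$. As $b^\iota_i<a^{\iota+1}_i<\delta_i$, we get $\Phi(s\,r^\mu,k_\iota,\vec a^\iota,\vec b^\iota)$. But $r^\mu=r^{\iota+1}r'$ for some $r'\in Q(\gamma_1)\s Q(a_2^\iota)$. So $\Phi(s\,r^{\iota+1},k_\iota,\vec a^\iota,\vec b^\iota)$ holds, contradicting \eqref{fail}.
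\end{proof}

\subsection{Twins}

Fix a large enough regular cardinal $\Theta$. For each $v<\kappa$, choose $M_v\prec(H_\Theta,\in)$ of size $\mu$ with $\mu+1\s M_v$ and $\kappa,\vec c,v\in M_v$. Put $X_v:=M_v\cap\kappa$, and let $\overline X_v$ be its closure in $\kappa$, which again has size $\mu$.

\begin{defn}
Vertices $v,w<\kappa$ are \emph{twins} if:
\begin{itemize}
\item there is an isomorphism $\pi:(M_v,\in,\kappa,\vec c,v)\rightarrow(M_w,\in,\kappa,\vec c,w)$;
\item $R:=\overline X_v\cap\overline X_w$ is an initial segment of both $\overline X_v$ and $\overline X_w$, and $X_v\cap R=X_w\cap R$.
\end{itemize}
\end{defn}

\begin{lemma}\label{twins}
There is a partition of $\kappa$ into at most $\lambda$ sets of pairwise twins.
\end{lemma}
\begin{proof}
Fix distinct functions $r_\beta:\lambda\rightarrow2$ and injections $e_\beta:\beta\rightarrow\lambda$, for $\beta<\kappa$. For $\alpha<\beta<\kappa$, let $\Delta$ be the least point at which $r_\alpha$ and $r_\beta$ differ, and put $d(\alpha,\beta):=(e_\beta(\alpha),\Delta,r_\alpha(\Delta))$. Then $d(\cdot,\beta)$ is injective, and $d(\alpha,\beta)\neq d(\beta,\gamma)$ whenever $\alpha<\beta<\gamma$.

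Given $v$, let $\langle x_\iota\mid\iota<\tau\rangle$ be the increasing enumeration of $\overline X_v$. Classify $v$ according to the isomorphism type of $(M_v,\in,\kappa,\vec c,v)$, the ordinal $\tau<\mu^+$, the set $\{\iota\mid x_\iota\in X_v\}$, and the array $\langle d(x_\iota,x_{\iota'})\mid\iota<\iota'<\tau\rangle$. There are at most $\lambda^\mu=\lambda$ classes.

Let $w$ be in the class of $v$, let $\langle y_\iota\mid\iota<\tau\rangle$ enumerate $\overline X_w$, and suppose that $x_\iota=y_{\iota'}$. If $\iota<\iota'$, then $y_\iota<x_\iota<x_{\iota'}$ and $d(y_\iota,x_\iota)=d(x_\iota,x_{\iota'})$, which is impossible. By symmetry, $\iota=\iota'$. Since $d(\cdot,x_\iota)$ is injective, $x_{\iota''}=y_{\iota''}$ for all $\iota''<\iota$. It follows that $v$ and $w$ are twins.
\end{proof}

Theorem~C follows from Lemma~\ref{twins} and the next lemma.

\begin{lemma}\label{interleave}
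Twins are not adjacent.
\end{lemma}
\begin{proof}
Let $v\neq w$ be twins, with $\pi$ and $R$ as in the definition. Write $X:=X_v$ and $Y:=X_w$. We shall find $s\in Q(\kappa)$ with $c_s(v)=c_s(w)$.

The restriction of $\pi$ to $X$ is the order isomorphism onto $Y$. It fixes $X\cap R$ pointwise, and hence maps $X\setminus R$ onto $Y\setminus R$. These two sets are disjoint, they lie above $R$, and they are nonempty because $\pi(v)=w\neq v$. Note also that $M_v\cap\mu^+$ is an ordinal, which $\pi$ fixes pointwise.

Call $\gamma\in X\setminus R$ a \emph{cut} of $X$ if $\gamma=\min(X\setminus R)$, or $\gamma=\min(X\setminus y)$ for some $y\in Y\setminus R$. Define the cuts of $Y$ symmetrically.

\begin{claim}
There are only finitely many cuts, and each has cofinality greater than $\mu$.
\end{claim}
\begin{proof}
By symmetry, we consider only cuts of $X$. Between any two of them there is an element of $Y$. So the supremum of an increasing $\omega$-sequence of cuts would belong to $\overline X\cap\overline Y=R$, although all cuts lie above $R$.

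Let $\gamma$ be a cut; it is nonzero, as $0\in R$. If $\cf(\gamma)\le\mu$, then $X\cap\gamma$ is cofinal in $\gamma$ by elementarity, where for successor $\gamma$ this means that $X$ contains the predecessor of $\gamma$. This is impossible if $\gamma=\min(X\setminus y)$ with $y\in Y\setminus R$, since then $y<\gamma$ and $X\cap[y,\gamma)=\emptyset$. If $\gamma=\min(X\setminus R)$, then $X\cap\gamma\s Y$. So $\gamma$ is the successor of an element of $Y$ or a limit of elements of $Y$. In both cases $\gamma\in\overline Y$, and hence $\gamma\in R$, which is a contradiction.
\end{proof}

Let $\gamma_1<\dots<\gamma_{n-1}$ enumerate the cuts of $X$ together with the $\pi$-preimages of the cuts of $Y$, and let $\gamma_n:=\kappa$. All of these have cofinality greater than $\mu$, and $\gamma_1=\min(X\setminus R)$. By Lemma~\ref{plans} and elementarity, $M_v$ contains a plan $(k,\vec a,u)$ for $(\emptyset,v,\gamma_1,\dots,\gamma_n)$. We may assume that $a_i>\gamma_{i-1}$ for $i\ge 2$.

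Put $\gamma_i':=\pi(\gamma_i)$ and $a_i':=\pi(a_i)$. As $a_1\in X\cap\gamma_1\s R$, we have $a_1'=a_1$. The sequence $u$ has size at most $\mu$, so it is a subset of $M_v$. Its length is in $M_v\cap\mu^+$ and its values are in $X\cap R$, so $\pi(u)=u$. Also $\pi(k)=k$. Thus $(k,\vec a',u)$ is a plan for $(\emptyset,w,\gamma'_1,\dots,\gamma'_n)$, with the same color and the same opening sequence.

For $2\le i\le n$, let $I_i:=[\gamma_{i-1},a_i]$ and $I'_i:=[\gamma'_{i-1},a'_i]$.

\begin{claim}
These $2n-2$ intervals are pairwise disjoint.
\end{claim}
\begin{proof}
The intervals $I_i$ are clearly pairwise disjoint, as are the intervals $I'_i$. The endpoints of $I_i$ are in $X\setminus R$. If $y\in Y\cap I_i$, then $y\notin R$ and $y\notin X$, so $\min(X\setminus y)$ is a cut of $X$ strictly between $\gamma_{i-1}$ and $\gamma_i$, which is impossible. So $I_i$ misses $Y$, and symmetrically $I'_j$ misses $X$. Thus neither of $I_i,I'_j$ contains an endpoint of the other.
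\end{proof}

For $1\le i\le n$, let $b_i$ be the largest element of $\{a_1,\dots,a_n,a'_1,\dots,a'_n\}$ below $\gamma_i$, and let $b_i'$ be the largest one below $\gamma'_i$. Fix a strategy witnessing the existential quantifiers of \eqref{game} for $v$ with the bounds $\vec b$, and one for $w$ with the bounds $\vec b'$.

We build $s$ by playing the two strategies against each other. Start with $u_1:=u'_1:=u$, and run through the $2n-2$ intervals from left to right.

$\br$ On reaching $I_i$, let $t_{i-1}$ be the concatenation of everything appended since $u_{i-1}$. This was appended on behalf of intervals $I'_j$ lying below $\gamma_{i-1}$, and for these we have $a'_j\le b_{i-1}$. So $t_{i-1}\in Q(b_{i-1})$. Append the response $u_i\in Q(a_i)$ of the strategy for $v$.

$\br$ On reaching $I'_i$, append in the same way the response $u'_i\in Q(a'_i)$ of the strategy for $w$.

Whatever is appended after $u_n$ belongs to $Q(b_n)$, and whatever is appended after $u'_n$ belongs to $Q(b'_n)$. So the resulting sequence $s$ is the outcome of a legal play according to each of the two strategies. Hence $c_s(v)=k=c_s(w)$. As $c_s$ is chromatic, $v$ and $w$ are not adjacent.
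\end{proof}

\begin{remark}
Under $\gch$, the bound in Theorem~C is attained. By \cite{EH68}, the shift graph on pairs from an infinite cardinal $\nu$ has chromatic number $\min\{\theta\mid 2^\theta\ge\nu\}$. So the shift graph on $\lambda^+$ has chromatic number $\lambda$, and this drops to $\mu$ when $\lambda^+$ is collapsed by $\coll(\mu^+,\lambda^+)$.
\end{remark}

\section{Consistency results}\label{consistency}

\subsection{The L\'evy collapse}

\begin{thm}\label{levy}
Suppose that $\mu<\kappa$ are infinite regular cardinals and $g$ is generic for $\coll(\mu^+,{<}\kappa)$.
\begin{enumerate}
\item If $\kappa$ is weakly compact, then in $V[g]$, every graph of size $\mu^{++}$ whose smaller subgraphs have chromatic number at most $\mu$ has chromatic number at most $\mu^+$.
\item If $\kappa$ is strongly compact, then in $V[g]$, for every infinite $\lambda$ with $\lambda^\mu=\lambda$, every graph of size $\lambda^+$ whose subgraphs of size at most $\mu^+$ have chromatic number at most $\mu$ has chromatic number at most $\lambda$.
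\end{enumerate}
\end{thm}
\begin{proof}
In $V[g]$, we have $\kappa=\mu^{++}$ and $(\mu^+)^\mu=\mu^+$. So in both cases, by Theorem~C, it suffices to show that the given graph $\mathcal G$ has chromatic number at most $\mu$ in a $\mu^+$-closed extension of $V[g]$. We use standard liftings of embeddings; see \cite{Cum}.

(1) Let $\mathcal G$ have vertex set $\kappa$, and let $\dot{\mathcal G}\s V_\kappa$ be a name for it. In $V$, fix transitive models $N,N'$ of $\zfc^-$, both closed under sequences of length less than $\kappa$, with $V_\kappa,\dot{\mathcal G}\in N$, and an elementary $j:N\rightarrow N'$ with critical point $\kappa$. The image of the collapse under $j$ factors as $\coll(\mu^+,{<}\kappa)\times\mathbb R$, where $\mathbb R:=\coll(\mu^+,[\kappa,j(\kappa)))$ is $\mu^+$-closed in $V[g]$. Let $g'$ be $\mathbb R$-generic over $V[g]$, and lift $j$ to $j:N[g]\rightarrow N'[g][g']$.

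By the $\kappa$-c.c., every bounded subset of $\kappa$ in $V[g]$ belongs to $N[g]$. So $N[g]$ satisfies that $\chr(\mathcal G\restriction\gamma)\le\mu$ for all $\gamma<\kappa$. By elementarity, $j(\mathcal G)\restriction\kappa=\mathcal G$ has a chromatic coloring into $\mu$ in $N'[g][g']\s V[g][g']$.

(2) Let $\mathcal G$ have vertex set $\nu:=(\lambda^+)^{V[g]}\ge\kappa$. Let $j:V\rightarrow N'$ be the ultrapower by a fine $\kappa$-complete ultrafilter on $\mathcal P_\kappa(\nu)$. There is $Y\in N'$ with $j[\nu]\s Y\s j(\nu)$ and $|Y|^{N'}<j(\kappa)$. Force with $\mathbb R$ and lift $j$ as before. In $N'[g][g']$, the set $Y$ has size at most $\mu^+$, so $j(\mathcal G)\restriction Y$ has a chromatic coloring $c$ into $\mu$. Then $c\circ(j\restriction\nu)\in V[g][g']$ is a chromatic coloring of $\mathcal G$.
\end{proof}

\begin{proof}[Proof of Theorem~B]
Given a weakly compact cardinal, pass to $L$ and apply Theorem~\ref{levy}(1) with $\mu=\aleph_0$. The extension satisfies $\gch$, and in it every graph of size and chromatic number $\aleph_2$ has a smaller subgraph that is uncountably chromatic. This gives (3), which implies (2).

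If $\kappa$ is as in (2), then $\square(\kappa)$ fails by Theorem~A. By a theorem of Todorcevic \cite{Tod87}, building on work of Jensen, a regular uncountable cardinal $\kappa$ at which $\square(\kappa)$ fails is weakly compact in $L$.
\end{proof}

Applying Theorem~\ref{levy}(2) with $\mu=\aleph_0$ over a model of $\gch$, we obtain:

\begin{cor}\label{global}
If $\gch$ holds and $\kappa$ is strongly compact, then $\coll(\aleph_1,{<}\kappa)$ forces that $\mathcal E(\aleph_0,\lambda^+)$ fails for every cardinal $\lambda$ of uncountable cofinality.\qed
\end{cor}

\subsection{Martin's Maximum and Rado's Conjecture}

Both of these principles refute $\square(\kappa)$ for all regular $\kappa\ge\aleph_2$, so we return to the models of \cite{LHR} and the $C$-sequence graph of \cite{Rin15}. What is new here is a better coloring of the small subgraphs.

\begin{fact}[{\cite[Corollary~4.8 and Theorem~3.12(2)]{LHR}}]\label{models}
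If $\zfc$ is consistent with a supercompact cardinal, then each of Martin's Maximum and Rado's Conjecture is consistent with the following. For every regular $\kappa>\aleph_2$, there is a $C$-sequence $\langle C_\alpha\mid\alpha<\kappa\rangle$ such that:
\begin{enumerate}
\item[(a)] for every limit $\alpha<\kappa$, either $C_\eta=C_\alpha\cap\eta$ for all $\eta\in\acc(C_\alpha)$, or else $\otp(C_\alpha)<\omega_2$ and $\nacc(C_\alpha)$ contains only successor ordinals;
\item[(b)] for every sequence $\langle A_i\mid i<\kappa\rangle$ of cofinal subsets of $\kappa$, there are stationarily many $\delta<\kappa$ such that $\min(C_\delta)\ge\min(A_0)$ and, for each $i<\delta$, some two consecutive elements of $C_\delta$ are in $A_i$.
\end{enumerate}
\end{fact}

Fix $\kappa$ and a sequence satisfying (a) and (b). Let $\Gamma$ be the set of nonzero limit ordinals $\alpha<\kappa$ for which the first alternative of (a) holds, so that $E^\kappa_{\ge\aleph_2}\s\Gamma$. Let $\mathcal G$ be the graph on $\Gamma$ in which the set of neighbors of $\beta$ below $\beta$ is
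$$N_\beta:=\{\alpha\in C_\beta\cap\Gamma\mid\min(C_\alpha)>\sup(C_\beta\cap\alpha)\ge\min(C_\beta)\}.$$
For $\alpha\in\Gamma$, put $I_\alpha:=[\min(C_\alpha),\alpha]$. The following are immediate for $\beta\in\Gamma$:
\begin{itemize}
\item the intervals $I_\alpha$, for $\alpha\in N_\beta$, are pairwise disjoint subsets of $I_\beta$;
\item if $\eta\in\acc(C_\beta)\cup\{\beta\}$, then $\eta\in\Gamma$, $C_\eta=C_\beta\cap\eta$ and $N_\eta=N_\beta\cap\eta$.
\end{itemize}

The next lemma is essentially \cite[Lemma~2.13]{LHR}.

\begin{lemma}\label{lower}
$\chr(\mathcal G)=\kappa$.
\end{lemma}
\begin{proof}
Let $c:\Gamma\rightarrow\theta$ with $\theta<\kappa$. Call a color $i$ \emph{good} if $\{\min(C_\alpha)\mid c(\alpha)=i\}$ is cofinal in $\kappa$. Fix $\epsilon<\kappa$ such that $c(\alpha)$ is good whenever $\min(C_\alpha)\ge\epsilon$. For good $i$, choose a cofinal $A_i\s c^{-1}\{i\}\setminus\epsilon$ such that $\alpha<\min(C_{\alpha'})$ for all $\alpha<\alpha'$ in $A_i$. For all other $i<\kappa$, let $A_i:=\Gamma\setminus\epsilon$. Take a limit ordinal $\delta>\theta$ as in (b). Then $\nacc(C_\delta)$ contains a limit ordinal, so $\delta\in\Gamma$. As $\min(C_\delta)\ge\epsilon$, the color $i:=c(\delta)$ is good. If $\alpha<\alpha'$ are consecutive elements of $C_\delta$ lying in $A_i$, then $\alpha'\in N_\delta$ and $c(\alpha')=c(\delta)$.
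\end{proof}

\begin{lemma}\label{small}
Suppose that either $\mu=\aleph_1$, or $\mu=\aleph_0$ and $\ma$ holds. Then $\chr(\mathcal G\restriction\delta)\le\mu$ for all $\delta<\kappa$.
\end{lemma}
\begin{proof}
We argue by induction on $\delta$. If $\cf(\delta)\le\mu$, which includes the zero and successor cases, then the vertex set is a union of at most $\mu$ sets that are singletons or are covered by the induction hypothesis. So assume that $\cf(\delta)>\mu$.

Call a club $D\s\delta$ a \emph{thread} if $C_\eta=D\cap\eta$ for all $\eta\in\acc(D)$. If there is a thread, let $D$ be one. Otherwise $\delta\notin\Gamma$, so that $\cf(\delta)=\omega_1$ and $\mu=\aleph_0$, and we let $D$ be any club in $\delta$ of order type $\omega_1$.

Call $\alpha\in\Gamma\cap\delta$ \emph{crossing} if $I_\alpha\cap D\neq\emptyset$, and in this case put $z(\alpha):=\min(I_\alpha\cap D)$. If $\alpha\in N_\beta$ and $\beta$ is not crossing, then $\min(D\setminus\alpha)=\min(D\setminus\beta)$. So the non-crossing vertices induce a disjoint sum of graphs, each bounded in $\delta$, and by induction they can be colored with $\mu$ colors.

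It remains to color the crossing vertices. We shall split them into countably many sets $Y$ such that $N_\beta\cap Y$ is finite for all $\beta\in Y$. Each such $Y$ can then be colored with $\aleph_0$ colors by recursion. The two bullets above yield the following observation.
\begin{itemize}
\item[$(\dagger)$] Suppose that $\beta\in\Gamma\cap\delta$, that $\alpha_0<\alpha_1<\cdots$ are crossing elements of $N_\beta$, and that $\eta=\sup_{m<\omega}\alpha_m$. Then the ordinals $z(\alpha_m)$ are distinct, $\eta\in\acc(D)\cap\Gamma$, and $\alpha_m\in N_\eta$ for all $m$.
\end{itemize}

$\br$ Suppose that $D$ is a thread. Let $Y_0$ be the set of crossing $\alpha\in D$ with $\min(C_\alpha)>\sup(D\cap\alpha)$, and let $Y_1$ consist of the other crossing vertices. Then $Y_0$ is independent. In the situation of $(\dagger)$, we have $C_\eta=D\cap\eta$, so all $\alpha_m$ are in $Y_0$. Hence $N_\beta\cap Y_1$ is finite for all $\beta\in\Gamma\cap\delta$.

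$\br$ Suppose that there is no thread. For $\eta\in\acc(D)\cap\Gamma$, let
$$L_\eta:=\{z(\alpha)\mid\alpha\in N_\eta\text{ is crossing}\}\s D\cap\eta.$$
By $(\dagger)$, it suffices to find $f:D\rightarrow\omega$ that is finite-to-one on every $L_\eta$, and then to split the crossing vertices according to the value of $f(z(\alpha))$.

Let $\mathbb P$ consist of all pairs $(p,F)$, where $p$ is a finite partial function from $D$ to $\omega$ and $F$ is a finite subset of $(\acc(D)\cap\Gamma)\times\omega$. Let $(q,F')\le(p,F)$ iff $q\supseteq p$, $F'\supseteq F$, and $q(x)\neq m$ whenever $(\eta,m)\in F$ and $x\in L_\eta\cap\dom(q)\setminus\dom(p)$. It is dense to put any given $x$ into $\dom(p)$, and any given $(\eta,m)$ into $F$. A filter meeting these $\aleph_1$ many dense sets provides $f$. So the following claim completes the proof.

\begin{claim}
$\mathbb P$ is c.c.c.
\end{claim}
\begin{proof}
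Suppose that $\langle(p_\xi,F_\xi)\mid\xi<\omega_1\rangle$ is an antichain. Let $y_\xi$ be the set of first coordinates of elements of $F_\xi$. By thinning out, we may assume that the $y_\xi$ all have the same size $n$, and that the sets $\dom(p_\xi)$ form a $\Delta$-system on whose root the $p_\xi$ agree. Let $x_\xi$ be the part of $\dom(p_\xi)$ outside the root. As $\otp(D)=\omega_1$, we may also assume that each $x_\xi$ is nonempty, and that $x_\zeta$ lies above $x_\xi\cup y_\xi$ whenever $\xi<\zeta$.

For $\xi<\zeta$, the set $x_\zeta$ misses $L_\eta$ for all $\eta\in y_\xi$. So incompatibility forces $x_\xi$ to meet $L_\eta$ for some $\eta\in y_\zeta$. For nonzero limit $\xi<\omega_1$, let $\gamma_\xi:=\sup(\bigcup_{\xi'<\xi}x_{\xi'})$. If $\zeta\ge\xi$, then for some $\eta\in y_\zeta$, the set $L_\eta\cap\gamma_\xi$ is cofinal in $\gamma_\xi$. For any $x<x'$ in $L_\eta$, the interval $[x,x')$ meets $C_\eta$. Hence $\gamma_\xi\in\acc(C_\eta)\cup\{\eta\}$, so that $\gamma_\xi\in\Gamma$ and $C_{\gamma_\xi}\sq C_\eta$.

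Consequently, among any $n+1$ of the clubs $C_{\gamma_\xi}$, two are $\sq$-comparable. By the Dushnik--Miller theorem $\omega_1\rightarrow(\omega_1,\omega)^2$, uncountably many of them form a $\sq$-chain. The union of this chain is a thread, which is a contradiction.
\end{proof}
This finishes the induction.
\end{proof}

The cardinal $\aleph_2$ needs a separate argument. The next lemma is a case of an unpublished result of Todorcevic and, independently, of Rinot, reported in \cite[Results~2.1]{LHR}. We include a proof that uses Todorcevic's methods from \cite{Tod89}.

\begin{lemma}\label{aleph2}
If $\ma$ holds and $2^{\aleph_0}=\aleph_2$, then $\mathcal E(\aleph_0,\aleph_2)$ holds.
\end{lemma}
\begin{proof}
Fix a $<^*$-increasing and unbounded sequence $\langle f_\alpha\mid\alpha<\omega_2\rangle$ of increasing functions in ${}^\omega\omega$. Join $\alpha<\beta$ by an edge iff $f_\alpha(n)\le f_\beta(n)$ for all $n$.

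To see that the chromatic number is $\aleph_2$, we find an edge in a given cofinal $B\s\omega_2$. Fix $\gamma<\omega_2$ such that $\{f_\alpha\mid\alpha\in B\cap\gamma\}$ is topologically dense in $\{f_\alpha\mid\alpha\in B\}$. Fix $m<\omega$ and a cofinal $B'\s B\setminus\gamma$ such that $f_\gamma(n)\le f_\beta(n)$ for all $\beta\in B'$ and $n\ge m$. Let $l$ be least such that $\{f_\beta(l)\mid\beta\in B'\}$ is infinite. Then, for some $t\in{}^l\omega$, the set $\{f_\beta(l)\mid\beta\in B'\ \&\ t\s f_\beta\}$ is infinite. Pick $\alpha\in B\cap\gamma$ with $t\s f_\alpha$, and $m'\ge\max\{l,m\}$ such that $f_\alpha(n)\le f_\gamma(n)$ for all $n\ge m'$. Any $\beta\in B'$ with $t\s f_\beta$ and $f_\beta(l)\ge f_\alpha(m')$ is adjacent to $\alpha$.

For the smaller subgraphs, it suffices by $\ma$ to show that the poset of finite partial chromatic colorings into $\omega$ is c.c.c. Let $p_\xi$, for $\xi<\omega_1$, be conditions, and enumerate $\dom(p_\xi)$ as $\{\alpha^\xi_i\mid i<k_\xi\}$ without repetitions. By thinning out, we may assume the following for some $m<\omega$:
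\begin{itemize}
\item $k_\xi$, $p_\xi(\alpha^\xi_i)$ and $f_{\alpha^\xi_i}\restriction m$ do not depend on $\xi$;
\item for $i\neq j$, the restrictions $f_{\alpha^\xi_i}\restriction m$ and $f_{\alpha^\xi_j}\restriction m$ are distinct, and they are pointwise incomparable if $p_\xi(\alpha^\xi_i)=p_\xi(\alpha^\xi_j)$;
\item for each $i$, the map $\xi\mapsto\alpha^\xi_i$ is constant or strictly increasing.
\end{itemize}
Then $p_\xi\cup p_\zeta$ is a condition unless $\alpha^\xi_i$ is adjacent to $\alpha^\zeta_i$ for some $i$. Choose $\zeta<\omega_1$ such that the tuples $\langle f_{\alpha^\xi_i}\mid i<k_\xi\rangle$ with $\xi<\zeta$ are dense in the set of all of these tuples. Choose $n$ such that $f_{\alpha^{\zeta+1}_i}(n)>f_{\alpha^\zeta_i}(n)$ for all nonconstant coordinates $i$, and then $\xi<\zeta$ such that $f_{\alpha^\xi_i}(n)=f_{\alpha^{\zeta+1}_i}(n)$ for all $i$. Then $p_\xi$ and $p_\zeta$ are compatible.
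\end{proof}

\begin{proof}[Proof of Theorem~D]
Work in the models of Fact~\ref{models}. Martin's Maximum implies $\ma$ and $2^{\aleph_0}=\aleph_2$ \cite{FMS}. For regular $\kappa>\aleph_2$, both clauses follow from Lemmas \ref{lower} and~\ref{small}. For $\kappa=\aleph_2$ in Clause~(1), use Lemma~\ref{aleph2}. The remaining instances, $\mathcal E(\aleph_0,\aleph_1)$ and $\mathcal E(\aleph_1,\aleph_2)$, are witnessed by complete graphs.
\end{proof}

The usual model of Rado's Conjecture is the L\'evy collapse of a supercompact cardinal to $\aleph_2$ \cite{Tod83}, and by Theorem~\ref{levy}, $\mathcal E(\aleph_0,\aleph_2)$ fails there. We leave the following open.

\begin{Q}\label{qrado}
Is Rado's Conjecture consistent with $\mathcal E(\aleph_0,\aleph_2)$?
\end{Q}

\begin{Q}
Is it consistent that $\mathcal E(\aleph_0,\kappa)$ fails for all $\kappa>\aleph_1$? In view of Corollary~\ref{global}, the remaining issue is the successors of singular cardinals of countable cofinality.
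\end{Q}

\end{document}
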